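\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.15in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\bY}{\mathbf{Y}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cH}{\mathcal{H}_2}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\fL}{\mathfrak{L}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\eps}{\varepsilon}
\newcommand{\id}{\mathrm{id}}
\newcommand{\HH}{\mathrm{HH}}
\newcommand{\HHH}{\mathrm{HHH}}
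\newcommand{\HY}{\mathrm{HY}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\wt}{wt}

\title[Hamiltonian vector fields and link homology]{Hamiltonian vector fields on the plane act on triply graded link homology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Lie algebra $\cH$ of polynomial Hamiltonian vector fields on the plane contains the positive half of the Witt algebra. We prove that $\cH$ acts on the $y$-ified triply graded homology of every link, extending the tautological operators and the Lefschetz $\fsl(2)$, as conjectured by Gorsky and Mellit. The fields tangent to a line act on the undeformed homology, and their Witt subalgebra recovers the action of Khovanov and Rozansky up to a twist.
\end{abstract}

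\maketitle
\tableofcontents

\section{Introduction}

\subsection{Motivation}
Triply graded link homology $\HHH(L)$ \cite{KR2,Kh} carries two families of cohomological operations of quite different origin. The first is due to Khovanov and Rozansky \cite{KR}: the vector fields $x^{m+1}\partial_x$, $m\geq 0$, which span the positive half of the Witt algebra, act on the homology of a framed link. Qi, Robert, Sussan and Wagner \cite{QRSW} and Gu\'erin and Roz \cite{GR1,GR2} developed analogous actions on $\mathfrak{gl}(N)$ homology. These operators preserve the homological degree.

The second family was found by Gorsky, Hogancamp and Mellit \cite{GHM}. It acts on the $y$-ified homology $\HY(L)$ of Gorsky and Hogancamp \cite{GH}, a deformation of $\HHH(L)$ with two variables $x_j,y_j$ for each link component. It consists of commuting `tautological' operators $F_k$, $k\geq1$. The operator $F_2$ has the hard Lefschetz property, so it belongs to an $\fsl(2)$-triple $(E,\mathsf h,F_2)$. Since $E$ is defined through the Lefschetz decomposition of homology, its commutators with the other $F_k$ are hard to control.

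For the unknot, $F_k=kx^{k-1}\partial_y$ and $E=\frac12 y\partial_x$. These fields generate the Lie algebra $\cH$ of Hamiltonian vector fields on the plane. Gorsky and Mellit \cite{GM} showed that the relations of $\cH$ hold for the torus knots $T(n,n+1)$. Guided by the action of $\cH$ on the cohomology of moduli spaces of Higgs bundles \cite{HMMS}, they conjectured that these relations hold for all links \cite[Conjecture 1.6]{GM}.

In this paper we prove their conjecture, and we locate the Witt algebra action of \cite{KR} inside the action of $\cH$.

The symmetry comes from the Drinfeld center of the category of Soergel bimodules. It is a known principle that the endomorphisms of the unit of a Drinfeld center carry a Poisson bracket and generate symmetries; see Francis \cite{Fr} and, for the field theory formulation, \cite{BBBDN}. A three-dimensional field theory behind $\HHH$ was proposed by Oblomkov and Rozansky \cite{OR}. Centers and traces of Hecke categories were computed by Ben-Zvi and Nadler \cite{BN}, by Gorsky, Hogancamp and Wedrich \cite{GHW}, and by Ho and Li \cite{HL}. The computation of \cite{GHW} is an essential input here.

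\subsection{Notations and definitions}
The ground field is $\C$. Let
\[
R=\C[x_1,\ldots,x_n],\qquad O=R[y_1,\ldots,y_n],\qquad W=S_n,
\]
where $W$ permutes the pairs $(x_i,y_i)$. Link homology has a Hochschild degree $a$, a cohomological degree $t$ and a $q$-degree. We call half of the $q$-degree the \emph{weight} and denote it $\wt$. The bidegrees $(\wt,t)$ of $x_i$ and $y_i$ are $(1,0)$ and $(-1,2)$. A superscript indicates the $t$-degree, except on $\HH$, $\HHH$, $\HY$ and $\Theta$, where it indicates the $a$-degree.

The algebra $O$ has the Poisson bracket
\begin{equation}\label{eq:pb}
\{f,g\}=\sum_i\bigl(\partial_{x_i}f\,\partial_{y_i}g-\partial_{y_i}f\,\partial_{x_i}g\bigr).
\end{equation}
For $n=1$ the fields $v_f=\{f,-\}$ form the Lie algebra $\cH\cong\C[x,y]/\C$. It is generated by the fields with Hamiltonians $x$, $x^2$, $x^3$ and $y^2$. The field $v_{x^iy^j}$ has $t$-degree $2j-2$. The fields of non-negative $t$-degree form the subalgebra $\fq\subset\cH$ of fields tangent to the line $y=0$. It contains the elements
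\[
L_m=v_{-x^{m+1}y}=x^{m+1}\partial_x-(m+1)x^my\,\partial_y,\qquad m\geq-1,
\]
which satisfy the Witt relations $[L_m,L_l]=(l-m)L_{m+l}$.

\subsection{Outline of the construction}
The action of \cite{KR} arises because symmetric vector fields act on Soergel bimodules and can be lifted to Rouquier complexes. We enlarge this picture by allowing Morita equivalences, and infinitesimal symmetries of every cohomological degree.

Let $\bH$ be the monoidal category of complexes of Soergel bimodules, and $\bA\subset\bH$ the subcategory generated by the unit. Then $\bH$ is an $(\bA,\bH)$-bimodule. A Rouquier complex with its dot-sliding homotopies is a functor between two such bimodules, and $\HY$ is a space of natural transformations. We show that the even infinitesimal symmetries of this configuration of categories form exactly the Poisson algebra $O^W$ (Theorem~\ref{th:sym}). The power sums $\sum_if(x_i,y_i)$ span a central extension of $\cH$ in it.

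A symmetry lifts to a Rouquier complex, and the lift is ambiguous only by a polynomial. So the relations of $\cH$ hold up to polynomials, and these can be detected on a few free modules. We identify $F_k$ by a direct computation, and $E$ by the uniqueness of $\fsl(2)$-triples. No chain level formula for $E$ is needed.

\subsection{Results}
We normalize the $\fsl(2)$-triple by $[F_2,E]=\mathsf h$, where $\mathsf h$ is the weight in the symmetric grading convention of \cite{GHM}.

\begin{theorem}\label{th:main}
For every oriented link $L$ there is a unique action of $\cH$ on $\HY(L)$ such that $v_{x^k}$ acts as $F_k$ for all $k\geq1$ and $v_{-y^2/4}$ acts as $E$. This action preserves the $a$-degree, is a link invariant, and satisfies
\[
[v_f,x_j]=-\partial_yf(x_j,y_j),\qquad [v_f,y_j]=\partial_xf(x_j,y_j).
\]
\end{theorem}

The Weyl element of $\fsl(2)$ conjugates $F_k$ into $\pm v_{y^k}$, so the dual operators of \cite{GM} are part of this action. By \cite[Remark 1.7]{GM}, the fields vanishing at the origin then act on the reduced homology of any knot. This settles both parts of the conjecture.

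\begin{theorem}\label{th:witt}
The Lie algebra $\fq$ acts on $\HHH(L)$. This action is an invariant of the oriented link, and the natural map $\HY(L)\to\HHH(L)$ is $\fq$-equivariant. If $L$ is the closure of a braid $\beta$, then the operators $L_m^{\mathrm{KR}}$, $m\geq 0$, of \cite{KR} are given by
\begin{equation}\label{eq:compare}
L_m^{\mathrm{KR}}=L_m-(m+1)J_m+r_m.
\end{equation}
Here $r_m$ is multiplication by a polynomial in the component variables, and $J_m$ comes from a natural endomorphism of the functor $\HH^a$ which acts on $\HH^a(R)=R\otimes\Lambda^a(\theta_1,\ldots,\theta_n)$ as $\sum_ix_i^m\theta_i\,\partial/\partial\theta_i$.
\end{theorem}

On $\HY(L)$ we have $L_m=\frac{2}{m+2}[F_{m+2},E]$, so the Witt algebra action is determined by the tautological operators. The term $J_m$ vanishes for $a=0$. In general it appears because the variables $\theta_i$ transform as vector fields in \cite{KR}, whereas they are invariant under $\cH$.

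\section{Preliminaries}

\subsection{Infinitesimal symmetries of a diagram}
Unless it is called ordinary or dg, a category is a presentable stable $\C$-linear $\infty$-category, and functors preserve colimits. We write $\Hom$ for the complex of morphisms, $\Ext$ for its cohomology, and $\bD(-)$ for the derived category of dg modules. Monoidal categories, bimodules and bimodule functors form the Morita category \cite[\S4.8]{HA}, \cite{JFS}. The Drinfeld center $\bZ(\mathbf C)$ is the category of endofunctors of the regular bimodule $\mathbf C$.

A \emph{diagram} $\fd$ is a finite list of entries. Each entry $c$ has a level $\ell$ and an associated complex $N_c$:
\begin{itemize}
\item a monoidal category $c$ has level $2$, and $N_c=\End_{\bZ(c)}(\one)$;
\item a bimodule $c$ over listed monoidal categories has level $1$, and $N_c=\End(\id_c)$ is computed among bimodule functors;
\item a functor $c$ between listed or regular bimodules has level $0$, and $N_c=\End(c)$.
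\end{itemize}
Automorphisms of a diagram are taken in the Morita category. In particular, they act on entries of level $2$ by invertible bimodules. We also use diagrams $(\bY;X_1,\ldots,X_r)$ consisting of a category, of level $1$ with $N_{\bY}=\End(\id_{\bY})$, and of some objects, of level $0$.

Let $K$ be a connective Artinian local commutative dg algebra with maximal ideal $\mathfrak m$. Let $G_K(\fd)$ be the fiber of $\Aut(\fd\otimes K)\to\Aut(\fd)$. Since $K$ is finite-dimensional, extension of scalars to $K$ commutes with $\Hom$. If $\fd'$ is obtained from $\fd$ by adding an entry $c$ of level $\ell$, there is a fiber sequence
\begin{equation}\label{eq:fib}
G_K(c)\to G_K(\fd')\to G_K(\fd),\qquad
\Omega^\ell G_K(c)\simeq 1+\Omega^\infty(N_c\otimes\mathfrak m),
\end{equation}
where $G_K(c)$ consists of automorphisms of $c$ with the other entries fixed.

By induction on the number of entries, a sufficiently high loop space of $G_K(\fd)$ preserves pullbacks along surjections of algebras $K$. Thus $K\mapsto BG_K(\fd)$ is an $r$-proximate formal moduli problem for some $r$. By \cite[Theorems 5.1.9 and 2.0.2]{DAGX}, such a functor maps universally to the formal moduli problem of a dg Lie algebra, and this map is an isomorphism on high homotopy groups. Let $\fL(\fd)$ be the cohomology of that dg Lie algebra. Concretely,
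\[
\fL^m(\fd)=\pi_j\,G_{\C[\eps]/\eps^2}(\fd),\qquad \deg\eps=-j-m,\quad j\gg0,
\]
and the bracket is the commutator (Samelson) product. We will use the following formal properties.

\begin{proposition}\label{pr:formal}
\textup{(a)} A construction on diagrams which is functorial in equivalences and commutes with extension of scalars induces a homomorphism of Lie algebras $\fL$. In particular, if $X,X'$ are parallel functors composed of entries of $\fd$ and identities, then $\fL(\fd)$ acts on $\Ext(X,X')$. These actions obey the Leibniz rule for both kinds of composition.

\textup{(b)} In the situation of \eqref{eq:fib} there is a long exact sequence
\[
\cdots\to H^{m+\ell}(N_c)\to\fL^m(\fd')\to\fL^m(\fd)\to H^{m+\ell+1}(N_c)\to\cdots.
\]
Its first map intertwines the action \textup{(a)} of $\fL(\fd')$ with the adjoint action. If $c$ is a bimodule, the last map is the difference of the actions of the two centers on $\id_c$. If $c$ is an object of $\bY$, it evaluates natural transformations at $c$. For $\ell=0$, an element of $\Ext(c,c)$ acts on $\Ext(X,c)$ by composition and on $\Ext(c,X)$ by minus composition.

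\textup{(c)} An automorphism of $\fd\otimes\C[\eps]/\eps^2$, $\deg\eps=0$, trivialized modulo $\eps$, defines an element of $\fL^0(\fd)$. This element acts on $\Ext$ groups by the coefficient of $\eps$.
\end{proposition}

\begin{proof}
Parts (a) and (c) follow from the functoriality of the associated dg Lie algebra, since for a complex $V$ this algebra is $\End(V)$. The sequence in (b) is the homotopy sequence of \eqref{eq:fib}, with its usual boundary maps. The action of $G_K(\fd')$ on $1+N_c\otimes\mathfrak m$ by transport of structure is the conjugation action on $\Omega^\ell G_K(c)$. On homotopy groups this is the Samelson product, which proves the equivariance.
\end{proof}

Suppose that $\bY=\bD(\mathcal D)$ for a dg category $\mathcal D$ with a closed central element $\kappa$ of degree $-1$. Then $\kappa$ defines a class in $\Ext^{-1}(\id_{\bY},\id_{\bY})=\fL^{-2}(\bY)$. Let $X,X'$ be dg modules over $\mathcal D[u]$, where $u$ is central and $du=\kappa$, and replace $X$ by a cofibrant resolution. The formula $\varphi\mapsto u\varphi-\varphi u$ defines a chain endomorphism of $\Hom_{\mathcal D}(X,X')$ of degree $-2$. We call it the \emph{secondary operation} of $\kappa$.

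\begin{lemma}\label{lm:sec}
The null-homotopies $u$ define a lift of $\kappa$ to $\fL^{-2}(\bY;X,X')$ which acts on $\Ext(X,X')$ by the secondary operation. It is the only lift if $\Ext^{-2}(X,X)=\Ext^{-2}(X',X')=0$.
\end{lemma}

\begin{proof}
The class $\kappa$ is represented by the sphere $1+\eps\kappa$ in $\Aut(\id_{\bY})=\Omega\Aut(\bY)$. A lift consists of contractions of its images in $\Aut(X)$ and $\Aut(X')$, and $\eps u$ provides them. Conjugation by $1+\eps\kappa$ on the complex of morphisms is strictly trivial, because $\kappa$ is central. The two contractions give a second trivialization, which differs from the strict one by $\eps[u,-]$. Uniqueness follows from Proposition~\ref{pr:formal}(b).
\end{proof}

\subsection{Dot-sliding homotopies and bimodule functors}
Let $\bS$ be the ordinary monoidal category of Soergel bimodules over $R$, with morphisms of all $q$-degrees. Set $\bH=\bD(\bS)$ and $\bA=\bD(R)$. The category $\bH$ is monoidal, and its compact objects are the bounded complexes of Soergel bimodules. The functor $\bA\to\bH$, $R\mapsto\one$, is monoidal and fully faithful.

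The left and right actions of $R$, denoted $x_i$ and $x_i'$, make $\bS$ linear over $R\otimes R$. For $w\in W$ consider the Koszul algebras
\[
\cK_w=(R\otimes R)[\xi_1,\ldots,\xi_n],\quad d\xi_i=x_i-x'_{w(i)},\qquad
\cC_w=\cK_w\otimes_{R\otimes R}R.
\]
If $w$ has $c$ cycles, then $R_w=H^0(\cC_w)$ is a polynomial ring in $c$ variables, and $\cC_w$ is quasi-isomorphic to $R_w[\xi_1,\ldots,\xi_c]$ with zero differential. Hence
\[
\Ext_{\cC_w}(R_w,R_w)=O_w:=\C[x_1,\ldots,x_c,y_1,\ldots,y_c].
\]
In particular $\bZ(\bA)=\bD(\cC_e)$ and $\Ext_{\bZ(\bA)}(\one,\one)=O$.

Let $\Phi_w$ be $\bH$ regarded as an $(\bA,\bH)$-bimodule, with the left action twisted by $w$. Let $\bY_w$ be the category of bimodule functors $\Phi_e\to\Phi_w$. An $\bH$-linear functor is multiplication by an object $X\in\bH$. Its $\bA$-linearity is a structure on $X$ of a module over the graph of $w$, which is resolved by $\cK_w$ \cite[Theorem 4.8.4.1]{HA}. So, with the twist taken in the matching direction,
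\[
\bY_w\simeq\bD(\bS\otimes_{R\otimes R}\cK_w).
\]
The functor $\Gamma=\Hom_{\bH}(\one,-)\colon\bY_w\to\bD(\cC_w)$ has a left adjoint. It is fully faithful because $\bA\to\bH$ is. We use it to regard $\bD(\cC_w)$ as a subcategory of $\bY_w$, and we denote the object $R_w$ by $\one_w$. This subcategory is generated by $\one_w$, since the free module is a finite extension of shifts of $R_w$.

Taking $w=e$, we see that the action of the center of $\bA$ gives an isomorphism
\begin{equation}\label{eq:unit}
O\cong\Ext(\id_{\Phi_e},\id_{\Phi_e}).
\end{equation}
Thus $O$ acts on the identity functor of every $\bY_w$. Its action on $\one_w$ is through the quotient $O\to O_w$.

Let $T_\beta$ be the Rouquier complex \cite{Rou} of a braid $\beta$, with the convention $T_{\sigma_i}=[B_i\to R]$. Let $w$ be the permutation for which $x_i$ and $x'_{w(i)}$ lie on one strand. The dot-sliding homotopies make $T_\beta$ an object of $\bY_w$ \cite[Theorem 1.4]{GHM}. It is an equivalence $\Phi_e\to\Phi_w$, so
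\begin{equation}\label{eq:endT}
\Ext_{\bY_w}(T_\beta,T_\beta)\cong O.
\end{equation}

\subsection{Hochschild cohomology and central objects}
For $B\in\bS$ let $\Theta^a(B)\in\bH$ be the module $B'\mapsto\Ext^a_{R\otimes R}(B',B)$, placed in degree zero. Tensoring with a Soergel bimodule is exact, and its adjoint is tensoring with the dual. This gives isomorphisms
\[
B_1\otimes\Theta^a(B)\otimes B_2\cong\Theta^a(B_1\otimes B\otimes B_2),
\]
which are natural and associative. All these objects lie in the heart of the standard $t$-structure, so there are no higher coherences to check. Hence $\Theta^a$ is a bimodule endofunctor of $\bH$, that is, an object of $\bZ(\bH)$. The object $\Theta^0$ is the unit.

The complex $M_a:=\Gamma(T_\beta\Theta^a)$ is the termwise Hochschild cohomology $\HH^a(T_\beta)$. Therefore
\begin{equation}\label{eq:HY}
\begin{aligned}
\HHH^a(\beta)&=\Ext_{\cC_w}(\cC_w,M_a),\\
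\HY^a(\beta)&=\Ext_{\cC_w}(R_w,M_a)=\Ext_{\bY_w}(\one_w,T_\beta\Theta^a).
\end{aligned}
\end{equation}
Indeed, the Koszul resolution of $R_w$ over $R_w[\xi_1,\ldots,\xi_c]$ computes the second line by the complex $M_a[y_1,\ldots,y_c]$ with differential $d+\sum_jy_j\xi_j$. This is the complex of \cite{GH,GHM}.

\subsection{Tautological operators}
For $p\in R^W$ choose $\kappa_p\in\cK_w$ with $d\kappa_p=p(x)-p(x')$; it is unique up to a boundary. The right side vanishes on Soergel bimodules, so $\kappa_p$ is a closed central element of $\bS\otimes_{R\otimes R}\cK_w$. For $p_k=\sum_i x_i^k$ we take
\[
\kappa_{p_k}=\sum_i\frac{x_i^k-(x'_{w(i)})^k}{x_i-x'_{w(i)}}\,\xi_i .
\]
We need three results of \cite{GHM}, restated in cohomological grading.

\begin{itemize}
\item[(T1)] $T_\beta$ is a dg module over $\cK_w[u_1,\ldots,u_n]$, where $du_k=\kappa_{p_k}$ (Theorem 1.4).
\item[(T2)] Consequently $\HH(T_\beta)$ is a dg module over $R_w[\xi_1,\ldots,\xi_c,u_1,u_2,\ldots]$, where $du_k=k\sum_jx_j^{k-1}\xi_j$. Up to quasi-isomorphism and grading shift, this module is a link invariant (Theorems 1.7 and 1.8). So is $\HY(L)$ with the operators (Theorem 1.10)
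\begin{equation}\label{eq:F}
F_k=u_k+\sum_{j=1}^ckx_j^{k-1}\,\partial/\partial y_j .
\end{equation}
\item[(T3)] $F_2$ has the hard Lefschetz property with respect to $\mathsf h$, which is the weight up to a constant on each $\HY^a(\beta)$ (Theorem 1.11 and Corollary 1.12).
\end{itemize}

Let $u_k$ act by zero on $R_w$. On the Koszul resolution of $R_w$ it then acts by the adjoint of the second term of \eqref{eq:F}, with the opposite sign. Hence, for $k\leq n$, the operator $F_k$ is the secondary operation of $\kappa_{p_k}$ on $\Ext(\one_w,T_\beta\Theta^a)$. Changing $u_k$ by an element of $\cC_w$, as one does in passing between the two algebras of (T1) and (T2), does not affect its commutator with $\cC_w$-linear maps.

\section{The center of the category of Soergel bimodules}

The functor $\Gamma$ restricts central objects of $\bH$ to central objects of $\bA$. It sends $\Theta^a$ to $R\otimes\Lambda^a$, where $\Lambda^a=\Lambda^a(\theta_1,\ldots,\theta_n)$.

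\begin{theorem}\label{th:center}
The restriction map
\[
\Ext_{\bZ(\bH)}(\Theta^a,\Theta^a)\longrightarrow\Ext_{\bZ(\bA)}(R\otimes\Lambda^a,R\otimes\Lambda^a)=O\otimes\End(\Lambda^a)
\]
is injective. For $a=0$ its image is $O^W$.
\end{theorem}

\begin{proof}
The forgetful functor $\bZ(\bH)\to\bH$ is conservative and preserves colimits. Hence its left adjoint $I$ takes the objects of $\bS$ to compact generators of $\bZ(\bH)$. Since $\bS$ is pivotal, the underlying object of $I(X)$ is the derived coend $\int^{B\in\bS}B\otimes X\otimes B^\vee$, and
\[
\Hom(I(X),I(X'))=\int^{B\in\bS}\Hom(X\otimes B,B\otimes X').
\]
Thus the objects $I(X)$ span the derived horizontal trace of $\bS$. This is the usual description of a center by the tube category; compare \cite{BN,HL}.

By \cite[Theorem 1.8]{GHW}, the trace of the unit generates the derived horizontal trace under cones and summands. By \cite[Theorems 1.2, 1.3 and Remark 1.5]{GHW}, its dg algebra of endomorphisms $\mathcal B$ has cohomology
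\[
H^*(\mathcal B)=\cC_e\rtimes W,
\]
where $\cC_e=R[\xi_1,\ldots,\xi_n]$ is the image of the corresponding algebra for $\bA$. So $\Hom(I(\one),-)$ identifies $\bZ(\bH)$ with $\bD(\mathcal B)$, and it identifies $\Gamma$ with restriction along $\cC_e\to\mathcal B$.

The module $M=R\otimes\Lambda^a$ is concentrated in degree zero. Consider the spectral sequence
\[
\Ext_{\cC_e\rtimes W}(M,M)=\Ext_{\cC_e}(M,M)^W\ \Longrightarrow\ \Ext_{\mathcal B}(M,M).
\]
The $s$-th column of $\Ext_{\cC_e}(M,M)=O\otimes\End(\Lambda^a)$ consists of the elements of degree $s$ in the $y_i$, and it has total degree $2s$. So the spectral sequence degenerates, with one column in each even degree. Comparing it with the same spectral sequence for $\cC_e$, we see that restriction is the inclusion of the $W$-invariants.

For $a=0$ the group $W$ acts on $M=R$ by permutations, possibly twisted by a character. The character does not affect the action on $\Ext(M,M)=O$, which permutes the pairs $(x_i,y_i)$.
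\end{proof}

\section{Hamiltonian symmetries of the category of Soergel bimodules}

\subsection{Main theorem}
Fix $w\in W$ and consider the diagram
\[
\fd_0=(\bA,\bH,\Phi_e,\Phi_w).
\]
The two bimodules count as separate entries even if $w=e$.

\begin{theorem}\label{th:sym}
There are isomorphisms $(O^W)^{m+2}\to\fL^m(\fd_0)$, $f\mapsto D_f$, for all even $m$, with the following properties.
\begin{itemize}
\item[(a)] $[D_f,D_g]=D_{\{f,g\}}$, and $D_f$ acts on the algebra \eqref{eq:unit} as $\{f,-\}$.
\item[(b)] For $p\in R^W$, the image of $D_p$ in $\fL^{-2}(\bY_w)$ is the class of $\kappa_p$.
\end{itemize}
\end{theorem}

We first construct the symmetries in (b).

\begin{lemma}\label{lm:taut}
For $p\in R^W$ there is an element of $\fL^{-2}(\fd_0)$ whose component in $\fL^{-2}(\bA)=O^0$ is $p$, and whose images in $\fL^{-2}(\bY_e)$ and $\fL^{-2}(\bY_w)$ are the classes $\pm\kappa_p$. The sign depends only on conventions.
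\end{lemma}

\begin{proof}
Put $C=R^W$. Symmetric polynomials act in the same way on the two sides of a Soergel bimodule. Hence $\bA$ and $\bH$ are $C$-linear monoidal categories, and $\Phi_e,\Phi_w$ are $C$-linear bimodules.

An invertible $C\otimes K$-module $Q$ therefore gives invertible central objects of $\bA\otimes K$ and $\bH\otimes K$, whose actions on each of the two bimodules are identified. These data form a loop in $\Aut(\fd_0\otimes K)$. We obtain a map
\[
B\mathrm{GL}_1(C\otimes K)\to\Omega\Aut(\fd_0\otimes K).
\]
The image of the sphere $1+\eps p$ is an element of $\fL^{-2}(\fd_0)$, and its component in $\fL^{-2}(\bA)$ is $p$ by construction.

The loop associated with $Q$ induces an automorphism of the identity functor of $\bY_w\otimes K$. A bimodule functor $X$ commutes with multiplication by $Q$ in two ways, by its $\bA$-linearity and by its $\bH$-linearity. The value of the automorphism at $X$ is the ratio of these two isomorphisms.

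The two $C$-linear structures make $X$ a module over $C\otimes^{\mathrm L}_{C\otimes C}C=C\otimes S^1$, acting through the natural map
\begin{equation}\label{eq:loop}
C\otimes S^1\longrightarrow\cK_w\otimes_{R\otimes R}(R\otimes_CR).
\end{equation}
The ratio is the monodromy of $Q$ along $S^1$. On higher homotopy groups, monodromy is the map
\[
\pi_i\,\mathrm{GL}_1(C\otimes K)\to\pi_{i+1}\mathrm{GL}_1\bigl((C\otimes S^1)\otimes K\bigr)
\]
induced by $S^1_+\wedge C\to C\otimes S^1$. This is the Connes operator, so it sends $\eps p$ to $\pm\eps\,dp$.

The class $dp\in\mathrm{Tor}_1^{C\otimes C}(C,C)$ is represented by an element with differential $p\otimes1-1\otimes p$ in a free resolution of $C$. Therefore \eqref{eq:loop} sends it to $\kappa_p$. The argument for $\bY_e$ is the same.
\end{proof}

\subsection{Proof of Theorem~\ref{th:sym}}
By Proposition~\ref{pr:formal}(b) and Theorem~\ref{th:center},
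\[
\fL^m(\bA)=O^{m+2},\qquad\fL^m(\bH)=(O^W)^{m+2}.
\]
By \eqref{eq:unit}, each of the two bimodules has $H^*(N_c)=O$, and this algebra is even. For even $m$ we therefore have an exact sequence
\[
0\to\fL^m(\fd_0)\to O^{m+2}\oplus(O^W)^{m+2}\to O^{m+2}\oplus O^{m+2}.
\]
The last map sends $(f,g)$ to $(f-g,\,w^{\pm1}(f)-g)$. So the projection to $\fL(\bA)=O$ is injective on the even part of $\fL(\fd_0)$, and its image is $O^W$. This defines $D_f$. We choose the overall sign of the identification $\fL(\bA)=O$ so that the sign in Lemma~\ref{lm:taut} is positive. This proves (b).

Let $\{f,g\}'$ denote the action of $f\in\fL(\bA)$ on $g\in\Ext_{\bZ(\bA)}(\one,\one)=O$. By Proposition~\ref{pr:formal}(b) this is also the Lie bracket of $\fL(\bA)$, so it is skew-symmetric. By Proposition~\ref{pr:formal}(a) it is a derivation in $g$. Hence it is a Poisson bracket of degree $-2$.

For degree reasons $\{x_i,x_j\}'=0$ and $\gamma_{ij}=\{x_i,y_j\}'\in R$. Apply Lemmas~\ref{lm:sec} and~\ref{lm:taut} to $X=X'=\id_{\Phi_e}$. Formula \eqref{eq:F} for the trivial braid gives
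\[
\sum_ikx_i^{k-1}\gamma_{ij}=\{p_k,y_j\}'=kx_j^{k-1},\qquad1\leq k\leq n.
\]
The Vandermonde determinant is non-zero, so $\gamma_{ij}=\delta_{ij}$.

Finally, $\{y_i,y_j\}'$ is homogeneous linear in the $y$ variables. By the Jacobi identity its bracket with every $x_l$ vanishes, so it is zero. Thus $\{\,,\}'$ is the bracket \eqref{eq:pb}, which proves (a). \qed

\section{The action on link homology}

\subsection{Lifting symmetries to Rouquier complexes}
Let $\beta$ be a braid with permutation $w$. Choose a braid $\beta_0$ with the same permutation which is conjugate to a product of distinct generators $\sigma_i$. The pure braid group is normally generated by the squares $\sigma_i^2$. Hence there is a sequence $\beta_0,\ldots,\beta_r=\beta$ in which consecutive braids differ by a crossing change. Put
\[
\fd=(\fd_0;\ \Theta^1,\ldots,\Theta^n,\ \one_w,\ T_{\beta_0},\ldots,T_{\beta_r}),
\]
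and let $\fn$ be the direct sum of $\Ext(c,c)$ over the entries $c$ of level $0$.

By Theorem~\ref{th:center} and \eqref{eq:endT}, the bigraded space $\fn$ embeds in a sum of copies of $O$ and $O_w$. So $\fn$ lives in even non-negative degrees, and all weights of $\fn^2$ are at least $-1$. For even $m$, Proposition~\ref{pr:formal}(b) gives an exact sequence
\begin{equation}\label{eq:ext}
\fn^m\to\fL^m(\fd)\to(O^W)^{m+2}\to0.
\end{equation}
All entries of $\fd$ are $q$-graded. The automorphism $1+\eps\wt$ defines an element $\mathbf d\in\fL^0(\fd)$ which acts on all $\Ext$ groups by the weight. It lies over $-\sum_ix_iy_i$.

The diagram $\fd$ determines the subcategory $\bD(\cC_w)\subset\bY_w$ generated by $\one_w$, and the right adjoint $\Gamma$ of its inclusion. So there are homomorphisms
\begin{equation}\label{eq:la}
\fL(\fd)\to\fL(\bY_w;\one_w,T_\beta\Theta^a)\to\fl_a:=\fL(\bD(\cC_w);R_w,M_a).
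\end{equation}
The algebra $\fl_a$ acts on $\HY^a(\beta)$ by \eqref{eq:HY}. By a \emph{scalar} in $\fl_a$ we mean the image of a scalar endomorphism of $M_a$. Scalars are central.

\begin{proposition}\label{pr:hom}
There is a homomorphism $\cH\to\fl_a$, compatible with the $t$-degree, with the following properties. For $1\leq k\leq n$ it sends $v_{x^k}$ to the class of $\kappa_{p_k}$ with the null-homotopies $0$ on $R_w$ and $u_k$ on $M_a$. It sends $v_{-xy}$ to the sum of $\mathbf d$ and a scalar. The image of $v_f$ acts on $O_w$ as $\{\sum_jf(x_j,y_j),-\}$.
\end{proposition}

The proof uses three kinds of $\fL(\fd)$-modules, which we call \emph{test modules}.

\begin{lemma}\label{lm:test}
\begin{itemize}
\item[(a)] $\Ext_{\bY_e}(\id_{\Phi_e},\Theta^a)$ is the free $O$-module $O\otimes\Lambda^a$.
\item[(b)] If $\beta_-$ is obtained from $\beta_+$ by making a positive crossing negative, then $\Ext_{\bY_w}(T_{\beta_+},T_{\beta_-})$ is free of rank one over $O$.
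\item[(c)] $\Ext_{\bY_w}(\one_w,T_{\beta_0})$ is free of rank one over $O_w$.
\end{itemize}
In each case the generators lie in a single bidegree.
\end{lemma}

\begin{proof}
The modules have the form $\Ext_{\cC_v}(R_v,M)$, where $v=e,e,w$ and $M$ is
\[
\HH^a(R),\qquad\Hom_{\bH}(T_{\beta_+},T_{\beta_-}),\qquad\HH^0(T_{\beta_0}),
\]
respectively. It suffices to show that the cohomology of $M$ sits in one degree and is free over $R_v$ on the stated generators. Then $M$ is quasi-isomorphic to a shift of a sum of copies of $R_v$.

This is clear in case (a). In case (b), $M\simeq\Hom_{\bH}(\one,T_{\sigma_i}^{-2})$, and $T_{\sigma_i}^{-2}\simeq[R\to B_i\to B_i]$. Applying $\Hom(\one,-)$ gives $[R\xrightarrow{\,1\,}R\xrightarrow{\,0\,}R]$. In case (c), conjugation and positive Markov moves reduce $\beta_0$ to a trivial braid, and they preserve $\HH^0$ up to shift \cite{Kh}.
\end{proof}

\begin{lemma}\label{lm:rigid}
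Suppose that an even element $\rho\in\fL(\fd)$ lies over $0\in O^W$ and acts on the space of generators of each test module by a number. Then the image of $\rho$ in $\fl_a$ is a scalar. It is zero if all these numbers are zero.
\end{lemma}

\begin{proof}
By \eqref{eq:ext}, $\rho$ comes from endomorphisms $\nu_a$ of $\Theta^a$, $\nu\in O_w$ of $\one_w$, and $b_i\in O$ of $T_{\beta_i}$. It acts on the three kinds of test modules by
\[
\nu_a,\qquad\pm(b_i-b_{i-1}),\qquad \bar b_0-\nu,
\]
where $\bar b_0$ is the image of $b_0$ in $O_w$. These actions are faithful, by Theorem~\ref{th:center} and Lemma~\ref{lm:test}. So each of these elements is a number, and it is zero in the last case of the statement.

The image of $\rho$ in $\fl_a$ comes from the pair of endomorphisms of $R_w$ and $M_a$ induced by $\nu$ and by $b_r+\nu_a$. Up to numbers, both are values of the natural transformation $b_0$ of the identity functor of $\bD(\cC_w)$. By Proposition~\ref{pr:formal}(b), the pair of values of a natural transformation maps to zero in $\fl_a$.
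\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr:hom}]
Since $\fn^{-2}=0$, the polynomial $p_k$, $k\geq0$, has a unique lift $\tilde F_k\in\fL^{-2}(\fd)$. The operator $\ad\mathbf d+2$ is invertible on the image of $\fn^2$. Hence $-\frac14\sum_iy_i^2$ has a unique lift $\tilde E\in\fL^2(\fd)$ with $[\mathbf d,\tilde E]=-2\tilde E$.

These elements kill the generators of all test modules. Indeed, $\tilde F_k$ lowers the $t$-degree and $\tilde E$ has bidegree $(-2,2)$, whereas $O$ has no elements of negative $t$-degree or of bidegree $(-2,2)$. Therefore the subalgebra $\fg\subset\fL(\fd)$ generated by $\tilde E$ and all $\tilde F_k$ kills the generators.

Embed the Lie algebra $\C[x,y]$ in $O^W$ by $f\mapsto\sum_if(x_i,y_i)$. It is generated by $y^2$ and the $x^k$, $k\geq0$. So by Theorem~\ref{th:sym}(a), $\fg$ maps onto $\C[x,y]$. By Lemma~\ref{lm:rigid}, the kernel maps to zero in $\fl_a$. We obtain a homomorphism $\C[x,y]\to\fl_a$.

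The objects $\one_w$ and $T_\beta\Theta^a$ have no negative self-extensions in $\bY_w$. Indeed, $T_\beta$ is invertible, and $\one_w$ and $\Theta^a$ are modules concentrated in degree zero over dg categories concentrated in non-positive degrees. By Theorem~\ref{th:sym}(b), Lemma~\ref{lm:sec} and (T1), the image of $\tilde F_k$, $1\leq k\leq n$, in the middle term of \eqref{eq:la} is the class given by $\kappa_{p_k}$ and $u_k$. For $k=0$ we have $\kappa_{p_0}=0$, and the image is zero. So our homomorphism factors through $\cH$.

The element $[\tilde F_2,\tilde E]$ lies over $-\sum_ix_iy_i$, as does $\mathbf d$. Their difference acts on the generators of each test module by a number, so by Lemma~\ref{lm:rigid} it maps to a scalar. The last assertion follows from Theorem~\ref{th:sym}(a), because $O\to O_w$ is equivariant.
\end{proof}

\subsection{Proof of Theorem~\ref{th:main}}
Present $L$ as the closure of a braid with $n\geq3$ strands. Proposition~\ref{pr:hom} gives an action of $\cH$ on each $\HY^a(\beta)$. By Lemma~\ref{lm:sec}, $v_{x^k}$ acts as $F_k$ for $k\leq n$. The commutators with $x_j$ and $y_j$ follow from the Leibniz rule. Let $e$ and $h$ be the operators of $v_{-y^2/4}$ and $v_{-xy}$.

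Put $\delta=\wt+t$. The variables $x_j$ and $y_j$ have $\delta=1$, and $\HY^a(\beta)$ is finitely generated over $O_w$. So the $\delta$-homogeneous pieces of $\HY^a(\beta)$ are finite-dimensional, and they are preserved by $F_2$ and $e$.

On each piece $h=[F_2,e]$ is traceless, and so is $\mathsf h$, by (T3). Both operators equal the weight up to a constant, so $h=\mathsf h$. An $\fsl(2)$-triple acting on a finite-dimensional space is determined by two of its members, $h$ and $F_2$. Hence $e=E$.

The operators $F_1,F_2,F_3,E$ generate the action. They are link invariants by (T2), so the action does not depend on the braid. Since $n$ can be taken arbitrarily large, $v_{x^k}$ acts as $F_k$ for every $k$. Uniqueness is clear. \qed

\subsection{Proof of Theorem~\ref{th:witt}}

\subsubsection{The action of $\fq$}
Add the free module $P=\cC_w$ to the diagram defining $\fl_a$, and let $\pi\colon P\to R_w$ be the augmentation. Both $\Ext(P,P)$ and $\Ext(P,R_w)$ vanish in positive degrees. In degree zero, composition with $\pi$ identifies both of them with $R_w$.

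By Proposition~\ref{pr:formal}(b), every element of $\fl_a$ of non-negative degree therefore has a unique lift to the larger diagram which kills $\pi$. By uniqueness, these lifts respect brackets. Thus $\fq$ acts on $\Ext(P,M_a)=\HHH^a(\beta)$. The map $\HY^a(\beta)\to\HHH^a(\beta)$ is composition with $\pi$, so it is equivariant.

\subsubsection{Markov move invariance}
Take two braids with the same closure, each with at least three strands. By (T2) we may identify the two diagrams $(\bD(\cC_w);R_w,M_a)$, after the usual shift of $a$. Under this identification the images of $v_x$, $v_{x^2}$ and $v_{x^3}$ in $\fl_a$ agree, and the images of $\mathbf d$ agree up to a scalar.

We may assume that $M_a\neq0$, so that $\HY^a\neq0$. The two images of $v_{-xy}$ differ by a scalar, and both act on $\HY^a$ as $\mathsf h$. So they agree.

It remains to compare the two images $e,e'$ of $v_{-y^2/4}$. The difference $e-e'$ commutes with the image of $v_{x^2}$ and has weight $-2$. The algebra $\fl_a$ is an extension of subquotients of
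\[
\Ext(R_w,R_w),\qquad\Ext(M_a,M_a),\qquad\Ext(\id_{\bD(\cC_w)},\id_{\bD(\cC_w)})[1].
\]
The last space is the Hochschild cohomology of $R_w[\xi_1,\ldots,\xi_c]$. All three spaces are finitely generated bigraded $O_w$-modules, so the part of $\fl_a$ with $\delta=0$ is finite-dimensional.

This part is a representation of our $\fsl(2)$, and it contains $e-e'$. A finite-dimensional representation has no highest weight vectors of weight $-2$, so $e=e'$. The two homomorphisms $\cH\to\fl_a$ now agree on generators. Hence the two actions of $\fq$ on $\HHH^a$ agree.

\subsubsection{Comparison with the Witt algebra action}
Let $\tau$ be the automorphism $1+\eps\sum_ix_i^{m+1}\partial_{x_i}$ of $R[\eps]/\eps^2$, where $\deg\eps=0$. It commutes with $W$. Twisting bimodules by $\tau$ gives an automorphism of $\fd_0\otimes\C[\eps]/\eps^2$. This automorphism canonically fixes $\Theta^a$, $\one_w$, $P$ and $\pi$.

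The equivariant structure on $T_\beta$ defined in \cite{KR} is a trivialization of its twist by $\tau$ in $\bH$. The twist is also trivial in $\bY_w$, because $\Ext^1_{\bY_w}(T_\beta,T_\beta)=0$. In both categories the trivializations form a torsor over $R$, so the one from \cite{KR} lifts to $\bY_w$. Choose trivializations for the other $T_{\beta_i}$ in the same way.

By Proposition~\ref{pr:formal}(c) we obtain an element $\lambda_m\in\fL^0(\fd)$. Its canonical lift acts on $\Ext_{\bY_w}(P,T_\beta\Theta^a)=\Ext_{\bH}(\one,T_\beta\Theta^a)$ as $L_m^{\mathrm{KR}}$.

The element $\lambda_m$ sends $x_i$ to $x_i^{m+1}$. By Theorem~\ref{th:sym} it lies over $-\sum_ix_i^{m+1}y_i$. By \eqref{eq:ext}, it differs from an element of $\fg$ lying over the same Hamiltonian by an element of $\fn^0$.

The components of this element at $\one_w$ and $T_\beta$ act on $\HHH^a(\beta)$ by multiplication by a polynomial $r_m\in R_w$. Its component at $\Theta^a$ is determined by its action on the generators of the test module $O\otimes\Lambda^a$. The algebra $\fg$ kills these generators, while $\lambda_m$ acts on $\theta_i=\partial_{x_i}$ by the Lie derivative $\theta_i\mapsto-(m+1)x_i^m\theta_i$. So this component is $-(m+1)J_m$, which proves \eqref{eq:compare}.

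In \cite{KR} Hochschild homology is used instead of cohomology. The two differ by tensoring with the module of top forms. This changes $L_m^{\mathrm{KR}}$ by $(m+1)\sum_ix_i^m$, which is absorbed in $r_m$. \qed

\end{document}
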